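\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}
\newtheorem{algorithm}{Algorithm}
\newtheorem*{assumption}{Assumption A.1}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Ac}{\mathcal{A}}
\newcommand{\Zc}{\mathcal{Z}}
\newcommand{\Lc}{\mathcal{L}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\ip}[1]{\langle #1\rangle}
\newcommand{\gap}{\operatorname{gap}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\intr}{\operatorname{int}}

\title{Self-concordant inclusions: The optimal iteration-complexity of generalized Newton-type methods}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the complexity of monotone inclusions whose feasible set has a $\nu$-self-concordant barrier and whose operator is accessed through scaled resolvents.
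We first give a single-phase inexact path-following method that starts from any interior point of the operator's domain and allows unbounded feasible sets.
Its cost is logarithmic in the initial data, whereas the bound of Tran-Dinh, Sun and Lu is linear in them.
We then prove that $\Theta(\sqrt\nu\ln(1/\varepsilon))$ resolvent calls are necessary and sufficient to reduce the gap by a factor $\varepsilon$, for all large $\nu$ and all $\varepsilon\le10^{-3}$.
The lower bound covers every deterministic algorithm, with an arbitrary metric at each call, and holds already for convex minimization.
It extends to randomized algorithms for monotone inclusions when $\ln(1/\varepsilon)\le\sqrt\nu$.
For linear programs in $n$ variables that are accessed through Newton systems, the deterministic complexity is $\Theta(\min\{n,\sqrt n\ln(1/\varepsilon)\})$.
\end{abstract}

\section{Introduction}

\subsection{Problem statement}
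We consider the following problem in a finite-dimensional Euclidean space:
\begin{equation}\label{eq:inc}
\text{Find $z^\star$ such that}\quad 0\in\Ac(z^\star)+\mathcal N_{\Zc}(z^\star).
\end{equation}
Here $\Ac$ is maximally monotone, and $\mathcal N_\Zc$ is the normal cone of a closed convex set $\Zc$ with a $\nu$-self-concordant barrier $F$.
Tran-Dinh, Sun and Lu \cite{TSL} call \eqref{eq:inc} a self-concordant inclusion.
They solve it by a two-phase method that evaluates one scaled resolvent of $\Ac$ per iteration.
From a pair $y^0\in\Ac(z^0)$ and a penalty parameter $t_0$, their main result \cite[Theorem 6]{TSL} bounds the number of iterations by
\begin{equation}\label{eq:old}
\mathcal O\Big(\frac{\kappa\,\|t_0\nabla F(z^0)+y^0\|^*_{\bar z}}{t_0}+\sqrt\nu\,\ln\frac{\sqrt\nu\,t_0}{\varepsilon}\Big).
\end{equation}
In this bound $\bar z$ is the analytic center of $\Zc$, and $\kappa=\nu+2\sqrt\nu$ for a general barrier.

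This leaves two questions.
The first term in \eqref{eq:old} needs an analytic center and can be exponential in the input length. Can it be removed?
More importantly, can a better choice of metrics, steps or paths reduce the second term?
We show that the first term can be replaced by a logarithm, and that the second is optimal.

\subsection{Our contributions}
\begin{itemize}
\item[(a)] (\emph{Algorithm})
We give a single-phase method whose cost is $\mathcal O(\sqrt\nu)$ times a logarithm of the data (Theorem~\ref{th:upper}).
It needs no analytic center, no central path for \eqref{eq:inc}, and no estimate of the distance to a solution.
\item[(b)] (\emph{Optimality})
From a centered starting point, the deterministic complexity of \eqref{eq:inc} is $\Theta(\sqrt\nu\ln(1/\varepsilon))$ (Theorem~\ref{th:main}).
There is no loss of logarithmic factors and no restriction linking $\varepsilon$ to $\nu$.
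\item[(c)] (\emph{Linear programming})
A deterministic method that sees the constraints of a linear program only through Newton systems needs $\Omega(\min\{n,\sqrt n\ln(1/\varepsilon)\})$ of them, and this is tight (Theorem~\ref{th:lp} and Remark~\ref{re:lp}).
\item[(d)] (\emph{Randomization})
Randomized algorithms for \eqref{eq:inc} need $\Omega(\min\{\nu,\sqrt\nu\ln(1/\varepsilon)\})$ calls (Theorems~\ref{th:main} and~\ref{th:rand}).
\end{itemize}
The lower bounds let the algorithm know $\Zc$ and $F$ completely and compute without limit between calls.
Its iterates need not be feasible or close to any path.

\subsection{Outline of the paper}
Section~\ref{sec:pre} fixes the tools and the oracle model.
Section~\ref{sec:alg} presents the method, and Section~\ref{sec:lower} the lower bounds.
Section~\ref{sec:disc} discusses earlier work and the cases left open.
The technical proofs are in the appendix.

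\section{Preliminaries: self-concordance, resolvents and accuracy}\label{sec:pre}

\subsection{Basic definitions}
We write $\|\cdot\|$ for the Euclidean norm, $e_j$ for the unit vectors, $\one$ for the all-ones vector, and $[n]=\{1,\dots,n\}$.
The restriction of $x$ to an index set $U$ is $x_U$, and $|x|$ is taken entrywise.
The local norms are $\|h\|_z=\ip{\nabla^2F(z)h,h}^{1/2}$ and $\|y\|_z^*=\ip{\nabla^2F(z)^{-1}y,y}^{1/2}$.

\begin{assumption}
(a) $F$ is a $\nu$-self-concordant barrier of $\Zc$ with $\nabla^2F\succ0$ and $\nu\ge1$.
(b) $\Ac$ is maximally monotone, and we are given $z^0\in\intr\Zc$ and $y^0\in\Ac(z^0)$.
(c) Problem \eqref{eq:inc} has a solution $z^\star$.
\end{assumption}

\subsection{Self-concordant functions and barriers}
We use standard facts from \cite[Chapter 4]{Nes}.
Let $G$ be standard self-concordant with $\nabla^2G\succ0$, and use its local norms.
If $\delta=\|d\|_z<1$, then $z+d$ is in the domain of $G$, and
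\begin{equation}\label{eq:sc}
\|\cdot\|^*_{z+d}\le\frac{\|\cdot\|_z^*}{1-\delta},\qquad
\|\nabla G(z+d)-\nabla G(z)-\nabla^2G(z)d\|_z^*\le\frac{\delta^2}{1-\delta}.
\end{equation}
For $z\in\intr\Zc$, the barrier satisfies $\|\nabla F(z)\|_z^*\le\sqrt\nu$ and $\ip{\nabla F(z),z'-z}\le\nu$ for all $z'\in\Zc$.
It also satisfies $\ip{\nabla F(z+h)-\nabla F(z),h}\ge\|h\|_z^2/(1+\|h\|_z)\ge\|h\|_z-1$ when $z+h\in\intr\Zc$.
Applying the last two facts at the midpoint of $z$ and $z'$ gives
\begin{equation}\label{eq:bar}
\ip{\nabla F(z),z'-z}+\|z'-z\|_z\le2\nu+2\le4\nu\qquad(z'\in\Zc).
\end{equation}

\subsection{The resolvent oracle and the gap function}
A \emph{query} is a symmetric matrix $Q\succ0$ together with a vector $u$.
Its \emph{answer} is the unique pair $(z,y)$ with
\[
y\in\Ac(z),\qquad Qz+y=u .
\]
Thus $z=(I+Q^{-1}\Ac)^{-1}(Q^{-1}u)$ is the scaled resolvent used in \cite{TSL}.
If $\Ac=\partial g$, then $z$ minimizes $\frac12\ip{Qz,z}-\ip{u,z}+g(z)$.

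We measure the accuracy of $z\in\Zc$ by
\[
\gap(z)=\sup\{\ip{y',z-z'}: z'\in\Zc,\ y'\in\Ac(z')\}.
\]
By monotonicity, $\gap(z)\le\sup_{z'\in\Zc}\ip{y,z-z'}$ for every $y\in\Ac(z)$.
If $\Ac=\partial g$, then $\gap(z)\le g(z)-\min_\Zc g$.
A lower bound for $\gap$ therefore applies to these two measures as well.

\begin{remark}
In \cite[Definition 4]{TSL}, a point $z\in\intr\Zc$ is an $\varepsilon$-solution if $\|y\|_z^*\le\varepsilon$ for some $y\in\Ac(z)$.
Our method meets this criterion too, but the criterion is too weak for lower bounds.
For a logarithmically homogeneous barrier, $\|y\|^*_{\tau z}=\tau\|y\|^*_z$.
If $\Ac$ is defined and bounded near the origin, then $\tau z$ meets the criterion for all small $\tau>0$, wherever the solution lies.
\end{remark}

\begin{definition}\label{de:comp}
An instance is \emph{centered} if it satisfies Assumption A.1 and comes with $t_0>0$ such that $\|\nabla F(z^0)+y^0/t_0\|^*_{z^0}\le1/8$.
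An algorithm is given $\Zc,F,z^0,y^0,t_0$ and learns about $\Ac$ only through queries.
Let $\mathcal C(\nu,\varepsilon)$ be the least $k$ such that some deterministic algorithm, on every centered instance with parameter $\nu$, uses at most $k$ queries and outputs $z\in\Zc$ with $\gap(z)\le\varepsilon\nu t_0$.
Define $\mathcal C_{\rm rand}(\nu,\varepsilon)$ in the same way for randomized algorithms that succeed with probability at least $1/2$ on each instance.
\end{definition}

The normalization is natural because a centered starting point has gap at most $5\nu t_0$, by Lemma~\ref{le:inv} below.

\section{A single-phase path-following generalized Newton method}\label{sec:alg}

Write $\|\cdot\|_0=\|\cdot\|_{z^0}$.
For $\omega\ge0$, the function
\[
F_\omega(z)=F(z)+\tfrac\omega2\|z-z^0\|_0^2
\]
is standard self-concordant. We denote its local norm by $\|\cdot\|_{z,\omega}$.
A large $\omega$ makes any starting point nearly central.
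The method lowers $\omega$ only when the iterates show that it is too large.

\begin{algorithm}[Single-phase inexact path-following]\label{alg}
Let $\sigma=1/(50\sqrt\nu)$.
If $y^0=0$, return $z^0$.
For a centered instance, use the given $t_0$ and set $\omega_0=0$.
Otherwise set $t_0=\|y^0\|_0^*/\sqrt\nu$ and $\omega_0=256\nu$.
For $k=0,1,\dots$, perform:
\begin{enumerate}
\item If $\omega_k\|z^k-z^0\|_0^2>16\nu$, take an \emph{up step}: $t_{k+1}=(1+\sigma)t_k$ and $\omega_{k+1}=\omega_k/(1+\sigma)$.
Otherwise take a \emph{down step}: $t_{k+1}=t_k/(1+\sigma)$ and $\omega_{k+1}=\omega_k$.
\item With $\omega=\omega_{k+1}$, find $z^{k+1}$ and $y^{k+1}\in\Ac(z^{k+1})$ such that
\[
\big\|y^{k+1}/t_{k+1}+\nabla F_\omega(z^k)+\nabla^2F_\omega(z^k)(z^{k+1}-z^k)\big\|^*_{z^k,\omega}\le1/100 .
\]
\end{enumerate}
\end{algorithm}

Step 2 is one query with $Q=t_{k+1}\nabla^2F_\omega(z^k)$, and it may be answered inexactly.
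The next two results are proved in Appendices~\ref{ap:inv} and~\ref{ap:upper}.

\begin{lemma}\label{le:inv}
Every iterate $(z,y,t,\omega)$ of Algorithm~\ref{alg} satisfies $z\in\intr\Zc$ and $\|\nabla F_\omega(z)+y/t\|^*_{z,\omega}\le1/8$. Moreover,
\begin{equation}\label{eq:cert}
\ip{y,z-z'}\le t\Big(5\nu+\tfrac\omega2\|z'-z^0\|_0^2-\tfrac\omega2\|z-z^0\|_0^2\Big)\qquad(z'\in\Zc).
\end{equation}
\end{lemma}

\begin{theorem}\label{th:upper}
Let Assumption A.1 hold, and let $C$ be a sufficiently large absolute constant.
\begin{itemize}
\item[(a)] Run Algorithm~\ref{alg} with $\omega_0=256\nu$, and let $R=\max\{1,\|z^\star-z^0\|_0\}$.
For every $\varepsilon>0$ and every
\[
k\ge C\sqrt\nu\,\ln\big(2\nu R\,(1+\|y^0\|_0^*/\varepsilon)\big),
\]
we have $\|y^k\|^*_{z^k}\le\varepsilon$ and $\ip{y^k,z^k-z'}\le\varepsilon(1+\|z'-z^0\|_0^2)$ for all $z'\in\Zc$.
\item[(b)] For a centered instance and $\omega_0=0$, we have $\gap(z^k)\le5\nu t_0(1+\sigma)^{-k}$.
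\end{itemize}
\end{theorem}

Part (a) gives an $\varepsilon$-solution in the sense of \cite{TSL}.
When $\Ac=\partial g$, it also gives $g(z^k)-g(z^\star)\le\varepsilon(1+R^2)$.
To compare it with \eqref{eq:old}, take $\Zc=[-1,1]$ with its logarithmic barrier, a constant operator $\Ac\equiv1$, and $z^0=1-\delta$.
The dependence on the start is of order $1/\delta$ in \eqref{eq:old}, and of order $\ln(1/\delta)$ here.

\section{Lower complexity bounds}\label{sec:lower}

\subsection{The optimal iteration-complexity}

\begin{theorem}\label{th:main}
There are absolute constants $c,C,\nu_0>0$ such that, for all $\nu\ge\nu_0$ and $0<\varepsilon\le10^{-3}$,
\[
c\sqrt\nu\ln(1/\varepsilon)\le\mathcal C(\nu,\varepsilon)\le C\sqrt\nu\ln(1/\varepsilon),
\qquad
\mathcal C_{\rm rand}(\nu,\varepsilon)\ge c\min\{\nu,\sqrt\nu\ln(1/\varepsilon)\}.
\]
The deterministic lower bound holds even if $\Ac$ is known to be the subdifferential of a convex function.
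\end{theorem}

We derive this theorem from three families of instances in Subsection~\ref{ss:pf}.
From now on, $n$ is larger than a suitable absolute constant, and
\[
M=10^6,\qquad \rho=M/\sqrt n,\qquad \gamma=1-\rho .
\]
We do not optimize constants.

In each family, the solution is built a few coordinates at a time.
Each query forces only a bounded number of new coordinates, and the scale shrinks by a factor $\gamma$ per round.
The difficulty is to keep later coordinates from contradicting earlier answers.
For deterministic algorithms, the following lemma does this for any number of rounds. It is proved in Appendix~\ref{ap:sel}.

\begin{lemma}\label{le:sel}
Consider the following game.
In round $0$, a vector $v^0$ is presented.
In round $l\ge1$, we name a set $J_l\subset[n]$; then a set $I_l\subset J_l$ with $|I_l|\le4$ is chosen, and a vector $v^l$ is presented.
All $v^l\in\R^n$ are nonnegative and have norm at most $1$.
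We can name sets with $|J_l|\ge0.95n$, depending only on earlier rounds, so that for every $i\ge0$,
\begin{equation}\label{eq:sel}
\sum_{l>i}\gamma^{l-i}\sum_{j\in I_l}v^i_j\le\frac{700}M .
\end{equation}
\end{lemma}

\subsection{Linear programs}
For a subspace $\Lc\subset\R^n$, consider
\begin{equation}\label{eq:lp}
\min\{\ip{\one,x}: x\in\one+\Lc,\ x\ge0\}.
\end{equation}
This is \eqref{eq:inc} with $\Zc=\R^n_+$, $F=-\sum_j\ln x_j$, and $\Ac(x)=\one+\Lc^\perp$ on $\one+\Lc$.
It is centered with $z^0=y^0=\one$, $t_0=1$ and $\nu=n$.
Here $\gap(x)$ is the objective error for feasible $x$, and is $+\infty$ off $\one+\Lc$.
After a shift of $u$, a query asks for the solution of the Newton system
\begin{equation}\label{eq:newton}
Qx+y=u,\qquad x\in\Lc,\qquad y\in\Lc^\perp .
\end{equation}
Any such system has a possible answer with a few large entries of both signs.

\begin{lemma}\label{le:spike}
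Let $J\subset U\subset[n]$ with $|J|\ge0.9n$, let $Q\succ0$ act on $\R^U$, and let $0\ne u\in\R^U$.
There are nonzero orthogonal vectors $x,y$ with $Qx+y=u$, and distinct $p_1,p_2,q_1,q_2\in J$, such that
\[
x_{q_1},\,-x_{q_2}\ge\|x\|/10,\qquad y_{p_1},\,-y_{p_2}\ge\|y\|/10 .
\]
\end{lemma}

The large entries serve as pivots. They reduce \eqref{eq:lp} to a problem of the same form with four fewer variables.
The proofs are in Appendices~\ref{ap:spike} and~\ref{ap:lp}.

\begin{theorem}\label{th:lp}
For every deterministic algorithm that makes at most $k\le n/80$ queries, there is a subspace $\Lc$ on which its output has gap at least $\gamma^{2k}n/4$.
\end{theorem}

\begin{remark}\label{re:lp}
The $n$ systems \eqref{eq:newton} with $Q=I$ and $u=e_j$ determine $\Lc$.
Together with Theorems~\ref{th:upper}(b) and~\ref{th:lp}, this shows that solving \eqref{eq:lp} to accuracy $\varepsilon n$, for $\varepsilon\le10^{-3}$, has deterministic complexity $\Theta(\min\{n,\sqrt n\ln(1/\varepsilon)\})$.
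\end{remark}

\subsection{Convex programs at arbitrary accuracy}
To go beyond $n$ queries, we use a nonlinear objective and a set that has corners at every scale.
The key step is that one query cannot come close to all candidates for the next piece of the solution.
Write $\operatorname{gr}(-Q)=\{(x,-Qx):x\in\R^n\}$.

\begin{lemma}\label{le:sep}
Let $Q\succ0$ act on $\R^n$, let $W\subset\R^n\times\R^n$ be a subspace of dimension at most $n/100$, and let $J\subset[n]$ with $|J|\ge0.9n$.
There are distinct $p,q\in J$ with the following property.
If $\|\xi\|,\|\zeta\|\le1/4$ and
\[
\big(\alpha(e_p+\xi),\ \beta(e_q+\zeta)\big)\in\operatorname{gr}(-Q)+W,
\]
then $\alpha=\beta=0$.
\end{lemma}

\begin{theorem}\label{th:cvx}
There are a convex body $\Zc\subset\R^{n+1}$, an $(n+1)$-self-concordant barrier for it, and a starting pair $(z^0,y^0)$, all depending only on $n$, with the following property.
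For every $k$ and every deterministic algorithm that makes at most $k$ queries, there is a finite convex function $G$ such that $\Ac=\partial G$ gives a centered instance with $t_0=16n^2$, and the output has gap at least $\gamma^{2k+2}/(20n)$.
\end{theorem}

The proofs are in Appendices~\ref{ap:sep} and~\ref{ap:cvx}.

\subsection{Randomized algorithms}
The last family uses a product of $n$ Lorentz cones, with the standard barrier and $\nu=2n$.
The proof is in Appendix~\ref{ap:rand}.

\begin{theorem}\label{th:rand}
Let $k\le n/4-1$.
There is a distribution of centered instances on a product of $n$ Lorentz cones, all with the same $z^0$, $y^0$ and $t_0=1/(8n)$, with the following property.
The output of every algorithm that makes at most $k$ queries, randomized or not, has gap at least $\gamma^{4k+4}/160$ with probability at least $9/10$.
\end{theorem}

\subsection{The proof of Theorem~\ref{th:main}}\label{ss:pf}
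The upper bound is Theorem~\ref{th:upper}(b).
For the lower bounds, suppose that $k$ queries suffice, and note that $\ln(1/\gamma)\le2M/\sqrt n$.

If $\varepsilon\ge\nu^{-11}$, apply Theorem~\ref{th:lp} with $n=\lfloor\nu\rfloor$.
Then $k>n/80$ or $\gamma^{2k}\le8\varepsilon$.
Both alternatives give $k\ge c\sqrt\nu\ln(1/\varepsilon)$.
If $\varepsilon<\nu^{-11}$, apply Theorem~\ref{th:cvx} with $n=\lfloor\nu\rfloor-1$.
Then $\gamma^{2k+2}\le320n^3\nu\varepsilon\le\sqrt\varepsilon$, and the same bound follows.
In both cases $\Ac$ is a subdifferential.

For randomized algorithms, apply Theorem~\ref{th:rand} with $n=\lfloor\nu/2\rfloor$.
Then $k>n/4-1$ or $\gamma^{4k+4}\le54\varepsilon\le\varepsilon^{0.4}$. \qed

\section{Discussion}\label{sec:disc}

The bound $\mathcal O(\sqrt\nu\ln(1/\varepsilon))$ for a general barrier goes back to Nesterov and Nemirovskii \cite{NN}.
Theorem~\ref{th:upper}(b) is essentially Phase 2 of \cite{TSL}; we include it because we need it for the gap function.
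For linear objectives on bounded sets, a logarithmic initialization cost is classical \cite[Section 4.2]{Nes}.
For convex minimization, Tran-Dinh, Kyrillidis and Cevher \cite{TKC} avoid a first phase, but they need an analytic center and a suitably chosen start.
Combining a central path with Tikhonov regularization is a known idea for complementarity problems \cite{ZL}.
What Theorem~\ref{th:upper}(a) adds is an adaptive rule with a logarithmic bound under Assumption A.1 alone.

The earlier lower bounds for interior-point methods that we know of concern particular algorithms or particular paths.
Todd and Ye \cite{TY} proved an $\Omega(n^{1/3})$ bound for long-step primal-dual methods.
Deza, Nematollahi and Terlaky \cite{DNT} and Mut and Terlaky \cite{MT} used redundant Klee--Minty cubes; the latter obtained $n^{1/2-\delta}$ iterations, for any $\delta>0$, for a predictor-corrector method.
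Allamigeon, Gaubert and Vandame \cite{AGV} showed that following the central path of a self-concordant barrier cannot be strongly polynomial.
Theorems~\ref{th:lp}--\ref{th:rand} restrict only the access to the data.

Our results are consistent with the known faster methods.
The bound of Lee and Sidford \cite{LS} depends on the rank, while in Theorem~\ref{th:lp} both $\Lc$ and $\Lc^\perp$ have dimension proportional to $n$.
Vladu \cite{Vla} uses M-matrix structure.
Ma, V\'egh and Vladu \cite{MVV} improve the dependence on the handicap of a complementarity problem, not the monotone case.
Soleymani, Farina and Jaillet \cite{SFJ} use a different oracle, the resolvent of $\Ac+\mathcal N_\Zc$.

Several tools are borrowed.
Resisting oracles are due to Nemirovski and Yudin \cite{NY}.
Lower bounds for Euclidean proximal and resolvent oracles appear in \cite{WS,PR}.
Hiding later directions behind a norm term is related to the wall function of \cite{BJLLS}.
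Lemma~\ref{le:sel} uses a pessimistic estimator in the sense of \cite{Rag}.

Two cases remain open.
We do not determine $\mathcal C_{\rm rand}$ when $\ln(1/\varepsilon)$ is much larger than $\sqrt\nu$.
Our randomized instances are nonlinear monotone operators, so we prove no randomized bound for linear programs or for convex minimization.
Finally, all our lower bounds count queries. They do not limit algorithms that read the constraint matrix directly.

\appendix
\section{Appendix: The proofs of technical results}

\subsection{The proof of Lemma~\ref{le:inv}: The neighborhood invariant}\label{ap:inv}
Let $r=\nabla F_\omega(z)+y/t$.
For a centered instance, the bound on $r$ holds initially by definition.
Otherwise $\|r\|_0^*\le2\sqrt\nu$ and $\nabla^2F_{\omega_0}(z^0)\succeq256\nu\nabla^2F(z^0)$, which gives the bound.

Suppose that it holds at $(z,y,t,\omega)$, and put $r_+=\nabla F_{\omega_+}(z)+y/t_+$ for the new parameters.
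In a down step, $r_+=(1+\sigma)r-\sigma\nabla F_\omega(z)$ and
\[
\|\nabla F_\omega(z)\|^*_{z,\omega}\le\sqrt\nu+\sqrt\omega\|z-z^0\|_0\le5\sqrt\nu .
\]
In an up step, $r_+=(r+\sigma\nabla F(z))/(1+\sigma)$, and the dual norm grows by a factor at most $\sqrt{1+\sigma}$.
In both cases $\|r_+\|^*_{z,\omega_+}\le0.23$.

Let $d=z_+-z$, and let $e$ be the residual in Step 2.
Monotonicity gives
\[
0\le\ip{y_+-y,d}/t_+=\ip{e-r_+,d}-\|d\|^2_{z,\omega_+},
\]
so $\|d\|_{z,\omega_+}\le1/4$.
By \eqref{eq:sc}, $z_+\in\intr\Zc$, and the new residual has norm at most $\frac43(\frac1{12}+\frac1{100})\le\frac18$.

For \eqref{eq:cert}, let $h=z'-z$. Then
\[
\ip{y,z-z'}/t=\ip{\nabla F_\omega(z)-r,h}\le\ip{\nabla F(z),h}+\tfrac18\|h\|_z+\tfrac18\sqrt\omega\|h\|_0+\tfrac\omega2\big(\|z'-z^0\|_0^2-\|z-z^0\|_0^2-\|h\|_0^2\big).
\]
Now use \eqref{eq:bar} and $\frac18s-\frac12s^2\le1$. \qed

\subsection{The proof of Theorem~\ref{th:upper}: The worst-case iteration-complexity}\label{ap:upper}
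If $\omega_0=0$, every step is a down step, and (b) follows from \eqref{eq:cert}.

For (a), monotonicity and \eqref{eq:inc} give $\ip{y^k,z^k-z^\star}\ge0$.
Hence \eqref{eq:cert} yields
\[
\omega_k\|z^k-z^0\|_0^2\le10\nu+\omega_kR^2 .
\]
An up step therefore requires $\omega_kR^2>6\nu$.
It follows that $\omega_k\ge5\nu/R^2$ and $\|z^k-z^0\|_0\le2R$ for all $k$.
If $m$ of the first $k$ steps are up steps, then $(1+\sigma)^m=\omega_0/\omega_k\le52R^2$. Thus
\begin{equation}\label{eq:tk}
t_k=t_0(1+\sigma)^{2m-k}\le(52R^2)^2\,t_0(1+\sigma)^{-k}.
\end{equation}
By \eqref{eq:cert}, $\ip{y^k,z^k-z'}\le128\nu t_k(1+\|z'-z^0\|_0^2)$.

It remains to bound $\|y^k\|_{z^k}^*$. If $\|h\|_{z^k}\le1$, then $z^k\pm h\in\Zc$.
Apply \eqref{eq:bar} at $z^0$ to these two points and average.
This gives $\|h\|_0\le4\nu+2\sqrt\nu R\le6\nu R$, so $\|h\|_{z^k,\omega_k}\le97\nu^{3/2}R$.
Also $\|y^k\|^*_{z^k,\omega_k}\le t_k(\frac18+\sqrt\nu+32\sqrt\nu R)\le34\sqrt\nu Rt_k$.
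Hence $\|y^k\|^*_{z^k}\le3300\nu^2R^2t_k$, and \eqref{eq:tk} completes the proof. \qed

\subsection{The proof of Lemma~\ref{le:sel}: Selecting coordinates}\label{ap:sel}
Let $\lambda=n^{1/5}$. For $i\le k$, put
\[
S_i(k)=\sum_{l=i+1}^k\gamma^{l-i}\sum_{j\in I_l}v^i_j,\qquad
\pi_i(k)=\gamma^{k-i}\exp\Big(\lambda S_i(k)-\frac{640\lambda}{\sqrt n}\sum_{l=i+1}^k\gamma^{l-i}\Big).
\]
Write $b_i=\gamma^{k+1-i}$. Let $J_{k+1}$ consist of the indices $j$ with
\[
\sum_{i\le k}(b_iv^i_j)^2\le\frac{40}{\rho n},\qquad
\sum_{i\le k}\pi_i(k)b_iv^i_j\le\frac{40}{\sqrt n}\sum_{i\le k}\pi_i(k)b_i .
\]
We have $\sum_ib_i^2\le1/\rho$ and $\sum_jv^i_j\le\sqrt n$.
By Markov's inequality, each condition excludes at most $n/40$ indices.

Now $\pi_i(k+1)=\gamma\pi_i(k)e^{s_i-t_i}$, where $s_i=\lambda b_i\sum_{j\in I_{k+1}}v^i_j$ and $t_i=640\lambda b_i/\sqrt n$.
The first condition gives $s_i=\mathcal O(n^{-1/20})$.
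So $s_i,t_i\in[0,1]$, and $e^{s_i-t_i}\le1+2s_i-t_i/2$.
The second condition gives $\sum_i\pi_i(k)s_i\le\frac14\sum_i\pi_i(k)t_i$. Therefore
\[
\sum_{i\le k+1}\pi_i(k+1)\le\gamma\sum_{i\le k}\pi_i(k)+1,
\]
and by induction this sum never exceeds $1/\rho$.

Let $m=\lceil\rho^{-1}\ln n\rceil$, so that $n^{-2}\le\gamma^m\le n^{-1}$.
For $k\le i+m$ we obtain $S_i(k)\le640/M+\lambda^{-1}\ln(n^2/\rho)$.
The terms of \eqref{eq:sel} with $l>i+m$ add at most $4/(\rho n)$.
For large $n$, the total is at most $700/M$. \qed

\subsection{The proof of Lemma~\ref{le:spike}: An answer with large entries}\label{ap:spike}
The claim is invariant under multiplying $Q$, $u$ and $y$ by a positive scalar.
We may therefore assume that $P=(I+Q)^{-1}$ has trace $|U|/2$.
Since $0\prec P\prec I$, at least $|U|/3$ indices have $P_{jj}\ge1/4$, and at least $|U|/3$ have $1-P_{jj}\ge1/4$.
Each kind includes at least $0.2n$ indices of $J$.

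Let $x^\circ=Pu\ne0$.
Only boundedly many entries of $x^\circ$ exceed $\|x^\circ\|/200$ in absolute value.
Only boundedly many entries in each column of $P$ exceed $1/200$ in absolute value.
So we can greedily choose distinct $q_1,q_2\in J$ of the first kind and $p_1,p_2\in J$ of the second kind such that, on these four indices, $|x^\circ_j|\le\|x^\circ\|/200$ and $|P_{ij}|\le1/200$ for $i\ne j$.

Put $d=e_{q_1}-e_{q_2}-e_{p_1}+e_{p_2}$, and for $s\ge0$ let
\[
x=x^\circ+sPd,\qquad y=x-sd=x^\circ-s(I-P)d .
\]
Then $Qx+y=u$.
The quadratic $s\mapsto\ip{x,y}$ is positive at $0$ and has negative leading coefficient. Take $s$ to be its positive root.
Then $\|x\|^2+\|y\|^2=\|sd\|^2=4s^2$, and $\|x^\circ\|\le\|x\|+2s\le4s$.
Each of $x_{q_1},-x_{q_2},y_{p_1},-y_{p_2}$ is at least $s(\frac14-\frac3{200}-\frac4{200})\ge s/5$.
Since $\|x\|,\|y\|\le2s$, the claim follows. \qed

\subsection{The proof of Theorem~\ref{th:lp}: The lower bound for linear programs}\label{ap:lp}
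We may assume that exactly $k$ queries are made.
We construct sets $[n]=U_0\supset\dots\supset U_k$ with $|U_l|=n-4l\ge0.95n$, and subspaces $\Lc_l\subset\R^{U_l}$ with $\Lc_0=\Lc$.
Round $l$ expresses $\Lc_{l-1}$ in terms of $\Lc_l$, which remains free.
We play the game of Lemma~\ref{le:sel} with $v^0=0$.

\paragraph{The form of one round.}
Abbreviate $U=U_{l-1}$ and $U'=U_l$.
We will choose a partition $U=B\cup N\cup U'$ with $|B|=|N|=2$, and matrices $V,S,T$.
Put $\tilde T=-T^\top-V^\top S$.
With the blocks in the order $B,N,U'$, define
\begin{equation}\label{eq:ext}
\begin{aligned}
\Lc_{l-1}&=\{(T\xi-S^\top x',\ \xi,\ x'+V\xi):\xi\in\R^N,\ x'\in\Lc_l\},\\
\Lc_{l-1}^\perp&=\{(\eta,\ \tilde T\eta-V^\top y',\ y'+S\eta):\eta\in\R^B,\ y'\in\Lc_l^\perp\}.
\end{aligned}
\end{equation}
The second formula holds because the two displayed vectors have inner product $\ip{x',y'}$, and the dimensions are complementary.

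System \eqref{eq:newton} minimizes a strictly convex quadratic over the subspace.
In \eqref{eq:ext}, minimizing over $\xi$ leaves a strictly convex quadratic in $x'$ that does not depend on $\Lc_l$.
By induction, the $l$th query reduces to a system \eqref{eq:newton} for $\Lc_{l-1}$, with data $(Q,u)$ fixed by the earlier rounds.
Its solution determines the answer to the original query.
If $u=0$, this solution is $0$ for every subspace, and we carry out the round with an arbitrary nonzero $u$ instead.

\paragraph{Answering the query.}
Apply Lemma~\ref{le:spike} with $J=J_l\cap U$.
Set $B=\{p_1,p_2\}$ and $N=\{q_1,q_2\}$, and let $\hat x=x/\|x\|$ and $\hat y=y/\|y\|$.
In the game, choose $I_l=B\cup N$ and present $v^l=(|\hat x|+|\hat y|)/2$, extended by zeros.

Write $\hat y_B=(\eta_1,-\eta_2)$, so that $\eta_1,\eta_2\in[0.1,1]$. Define
\[
\theta=\frac{(\eta_2,\eta_1)}{\eta_1+\eta_2},\qquad
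\phi=\frac{(1,-1)}{\eta_1+\eta_2},\qquad
S=\rho\,\one\theta^\top+\hat y_{U'}\phi^\top .
\]
Then $\theta_i\ge1/11$, $|\phi_i|\le5$, $S\one=\rho\one$ and $S\hat y_B=\hat y_{U'}$.
Define $\tilde\theta,\tilde\phi,V$ in the same way from $\hat x_N$ and $\hat x_{U'}$.
Then $V\one=\rho\one$ and $V\hat x_N=\hat x_{U'}$.

Let $b=-\hat y_N-V^\top\hat y_{U'}$.
Since $\hat x\perp\hat y$, we have $\ip{b,\hat x_N}=\ip{\hat x_B,\hat y_B}$. Hence
\[
T=\hat x_B\tilde\phi^\top+\phi b^\top-\ip{\hat x_B,\hat y_B}\,\phi\tilde\phi^\top
\]
satisfies $T\hat x_N=\hat x_B$ and $T^\top\hat y_B=b$.
The second identity says that $\tilde T\hat y_B=\hat y_N$.
Taking $x'=y'=0$ in \eqref{eq:ext} shows that $x\in\Lc_{l-1}$ and $y\in\Lc_{l-1}^\perp$, whatever $\Lc_l$ is.
So the answer never has to be revised.
Since $\rho\|\one\|\le M$, the norms of $V,S,T,\tilde T$ are bounded by an absolute constant.

\paragraph{Two completions.}
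Let $\tau_l=\gamma^l$.
Choose $C\subset U_k$ of size $\lceil n/3\rceil$ or $\lfloor0.6n\rfloor$, and set $\Lc_k=\{x:x_C=0\}$.
We construct nonnegative vectors with disjoint supports such that
\[
x^{(l)}\in\tau_l\one+\Lc_l,\qquad y^{(l)}\in\tau_l\one+\Lc_l^\perp,\qquad
\ip{\one,x^{(l)}},\ \ip{\one,y^{(l)}}\le\tfrac23\tau_ln .
\]
Their entries on $I_i$ will be at most $2\rho\tau_{i-1}n$ for each $i>l$.
For $l=k$, take $\tau_k$ times the indicator vectors of $C$ and of $U_k\setminus C$.

To pass from $l$ to $l-1$, put $\tau=\tau_{l-1}$ and $m_l=\ip{\one,x^{(l)}}$.
Extend $x^{(l)}$ by $x_N=0$ and
\begin{equation}\label{eq:xB}
\begin{aligned}
x_B&=\tau(\one-T\one)+S^\top(\tau_l\one-x^{(l)})\\
&=\tau(\one-T\one)+\rho(\tau_l|U'|-m_l)\,\theta+\ip{\hat y_{U'},\tau_l\one-x^{(l)}}\,\phi .
\end{aligned}
\end{equation}
The extension lies in $\tau\one+\Lc_{l-1}$: take $\xi=-\tau\one$ and $x'=x^{(l)}-\tau_l\one$ in \eqref{eq:ext}, and use $V\one=\rho\one$.

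The first term in the last line of \eqref{eq:xB} is $\mathcal O(\tau)$.
Each entry of the second is at least $0.28\rho\tau_ln/11\ge25000\,\tau\sqrt n$.
For the third, the entry bounds and \eqref{eq:sel} give
\[
|\ip{\hat y_{U'},x^{(l)}}|\le\tau_k\sqrt n+4\rho n\tau\sum_{i>l}\gamma^{i-l}\sum_{j\in I_i}v^l_j\le2801\,\tau\sqrt n .
\]
So each entry of the third term is at most $5\cdot2802\,\tau\sqrt n$ in absolute value. Hence $x_B\ge0$.

The entries of $\theta$ sum to $1$, and those of $\phi$ sum to $0$. Therefore
\begin{equation}\label{eq:rec}
m_{l-1}=\gamma m_l+\rho\tau_l|U'|+\tau\ip{\one,\one-T\one}.
\end{equation}
This gives $m_{l-1}\le\tau n(\frac23\gamma^2+\rho+\mathcal O(1/n))\le\frac23\tau n$.
It also shows that each entry of $x_B$ is at most $m_{l-1}-m_l\le2\rho\tau n$.
The extension of $y^{(l)}$ is symmetric, with $y_B=0$ and $y_N=\tau(\one-\tilde T\one)+V^\top(\tau_l\one-y^{(l)})$.
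This completes the construction.

For any feasible $x$ we have $\ip{\one,x-x^{(0)}}=\ip{y^{(0)},x}\ge0$, so the optimal value is $m_0$.
By \eqref{eq:rec}, $m_0$ equals $\gamma^km_k=\gamma^{2k}|C|$ plus a number independent of $C$.
The two completions thus give the same answers, while their optimal values differ by at least $\gamma^{2k}n/4$.
The common output is either infeasible for one of them, or has at least this gap for the one with the smaller value. \qed

\subsection{The proof of Lemma~\ref{le:sep}: Separation from a query}\label{ap:sep}
The claim is invariant under scaling the second factor of $\R^n\times\R^n$.
We may therefore assume that $(I+Q^2)^{-1}$ has trace $n/2$.
The orthogonal projector onto $\operatorname{gr}(-Q)^\perp=\{(Qy,y)\}$ has diagonal blocks $Q^2(I+Q^2)^{-1}$ and $(I+Q^2)^{-1}$, both of trace $n/2$.

Let $\Pi$ be the orthogonal projector onto $(\operatorname{gr}(-Q)+W)^\perp$.
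It differs from the previous projector by one of rank at most $n/100$.
So both diagonal blocks of $\Pi$ have trace at least $0.49n$.
Each block then has at least $0.32n$ diagonal entries of size at least $1/4$, and at least $0.22n$ of these are indexed by $J$.

Choose $p\in J$ with $\Pi_{pp}\ge1/4$.
At most $64$ entries in row $p$ exceed $1/8$ in absolute value.
So we can choose $q\in J\setminus\{p\}$ with $\Pi_{n+q,n+q}\ge1/4$ and $|\Pi_{p,n+q}|\le1/8$.
If the inclusion in the lemma holds, then
\[
\frac{\alpha^2+\beta^2}8\le\|\Pi(\alpha e_p,\beta e_q)\|^2=\|\Pi(\alpha\xi,\beta\zeta)\|^2\le\frac{\alpha^2+\beta^2}{16}.
\]
Hence $\alpha=\beta=0$. \qed

\subsection{The proof of Theorem~\ref{th:cvx}: The lower bound at arbitrary accuracy}\label{ap:cvx}
Put $a_l=\gamma^l$, $\eta=1/n$ and $w=\lfloor n/300\rfloor$.
In round $l\ge1$, we will choose distinct indices $p_l,q_l$ that were not used in the previous $w$ rounds.
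Starting from $\bar x_0=\bar y_0=0$ and $L_0=0$, define
\[
\begin{gathered}
\bar x_l=\bar x_{l-1}+a_l(e_{p_l}-\eta e_{q_l}),\qquad
\bar y_l=\bar y_{l-1}+a_l(e_{q_l}-\eta e_{p_l}),\\
L_l(x)=L_{l-1}(x)+\ip{\bar y_l-\bar y_{l-1},x-\bar x_l},\qquad
c_l(x)=L_l(x)+\tfrac12\|x-\bar x_l\|^2 .
\end{gathered}
\]
The affine function $L_l$ has gradient $\bar y_l$.

\paragraph{The feasible set.}
Let $\Sigma\subset[-2,2]^2$ be the set of finite sums $\sum_{l\ge1}a_l\sigma_l$, where each $\sigma_l$ is $0$, $(1,\eta)$ or $(-\eta,-1)$, and the nonzero terms are at least $w$ positions apart.
Every pair $((\bar x_l)_j,-(\bar y_l)_j)$ belongs to $\Sigma$.

The set $\Sigma$ is totally ordered in the componentwise order.
To see this, let two sequences first differ at position $l$.
By symmetry, assume that the first has $\sigma_l=(1,\eta)$.
Its tail from $l$ is at least $a_l(1,\eta)-2a_l\gamma^w(1,1)$.
The tail of the second is at most $\gamma a_l(1,\eta)+2a_l\gamma^w(1,1)$.
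Since $\rho\eta>4\gamma^w$, the first sum is larger in both components.

Hence $\Sigma$ lies in the graph of a nondecreasing function $\psi:\R\to[-2,2]$.
The convex function $\Phi(x)=\sum_j\int_0^{x_j}\psi$ depends only on $n$.
For every admissible choice of indices, it satisfies
\begin{equation}\label{eq:Phi}
-\bar y_l\in\partial\Phi(\bar x_l).
\end{equation}
Define
\[
\Zc=\{(x,s):\|x-e_1\|\le n,\ \Phi(x)\le s\le2n^2-\Phi(2e_1-x)\}.
\]
We have $|\Phi|\le n^2/2$ on the ball $\|x-e_1\|\le n$.
So $\Zc$ is a convex body, is symmetric about $z^0=(e_1,n^2)$, and contains every $(\bar x_l,\Phi(\bar x_l))$.

Let $F(z)=\ln\operatorname{vol}((\Zc-z)^\circ)$ be the universal barrier.
Lee and Yue \cite{LY} proved that the universal barrier of a convex body in $\R^d$ is a $d$-self-concordant barrier, so here $\nu=n+1$.
By symmetry, $\nabla F(z^0)=0$.
Put $y^0=(e_1,1)$.
The Dikin ellipsoid lies in $\Zc$, so $\|y^0\|^*_{z^0}\le\max_{z\in\Zc}\ip{y^0,z-z^0}\le2n^2=t_0/8$.

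We will take $G(x,s)=s+g(x)$ with $g$ convex and $e_1\in\partial g(e_1)$. The instance is then centered.
Minimizing over $s$ reduces a query for $\partial G$ to a query for $\partial g$.

\paragraph{Records.}
Some rounds $i$ create a \emph{record}.
It consists of a vector $d_i$ with $\|d_i\|\ge a_i/5$, and an affine function $\ell_i\le c_i$ with gradient $s_i=\bar y_i+d_i$.
We write $x_i'=\bar x_i+d_i$ and $f_i=c_i(x_i')$.
Record $0$ has $d_0=e_1$, and $\ell_0$ is the tangent of $c_0$ at $e_1$.

In the game of Lemma~\ref{le:sel}, we choose $I_l=\{p_l,q_l\}\subset J_l$.
We present $|d_l|/\|d_l\|$ if round $l$ creates a record, and $0$ otherwise.
At least $0.9n$ indices of $J_l$ were not used in the previous $w$ rounds; we call them available.

For every record $i$ and every $l\ge i$, we claim that
\begin{gather}
f_i-L_l(x_i')\ge\tfrac14\|d_i\|^2,\qquad L_l(\bar x_l)-\ell_i(\bar x_l)\ge\tfrac14\|d_i\|^2,\label{eq:slack}\\
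\|x_i'-\bar x_l\|,\ \|s_i-\bar y_l\|\le\tfrac n4\|d_i\|.\label{eq:size}
\end{gather}
The bounds \eqref{eq:size} follow from $\|\bar x_l-\bar x_i\|,\|\bar y_l-\bar y_i\|\le2a_i/\rho$.
For \eqref{eq:slack}, write $\Delta x_m=\bar x_m-\bar x_{m-1}$ and $\Delta y_m=\bar y_m-\bar y_{m-1}$.
We always have $\ip{\Delta y_m,\Delta x_{m'}}\ge-2\eta a_ma_{m'}$. Hence both
\[
L_l(\bar x_i)-L_i(\bar x_i)=-\!\!\sum_{i<m'\le m\le l}\!\!\ip{\Delta y_m,\Delta x_{m'}}
\quad\text{and}\quad
L_i(\bar x_l)-L_l(\bar x_l)=-\!\!\sum_{i<m<m'\le l}\!\!\ip{\Delta y_m,\Delta x_{m'}}
\]
are at most $2\eta a_i^2/\rho^2\le\|d_i\|^2/8$.
By \eqref{eq:sel}, both $|\ip{d_i,\bar x_l-\bar x_i}|$ and $|\ip{d_i,\bar y_l-\bar y_i}|$ are at most $10^{-3}a_i\|d_i\|\le\|d_i\|^2/8$.
Now \eqref{eq:slack} follows from $f_i=L_i(x_i')+\frac12\|d_i\|^2$ and from
\[
\ell_i(x)\le L_i(x)+\ip{d_i,x-\bar x_i}-\tfrac12\|d_i\|^2,
\]
which holds because $\ell_i\le c_i$.

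\paragraph{Answering the query in round $l$.}
Let the query be $(Q,u)$.
Let $W$ be the span of $(0,u)$, $(\bar x_{l-1},0)$, $(0,\bar y_{l-1})$, and the vectors $(x_i',0)$ and $(0,s_i)$ for records with $l-w\le i<l$.
Its dimension is at most $2w+3\le n/100$.
Choose $p_l,q_l$ among the available indices by Lemma~\ref{le:sep}.

Let $g_-$ be the maximum of the recorded affine functions.
Let $h$ be the convex function whose conjugate is
\[
h^*(s)=\max\Big\{c_l^*(s),\ \max_i\big(\ip{s,x_i'}-f_i\big)\Big\},
\]
where $i$ runs over the earlier records.
Then $h\le c_l$ and $h(x_i')\le f_i$.
By \eqref{eq:slack}, also $h\ge L_l$.

We answer with the pair $(x,y)$ that is correct for $\max\{g_-,h\}$. Thus
\[
y=u-Qx=\mu s+\sum_i\mu_is_i,\qquad s\in\partial h(x),
\]
where $(\mu,\mu_i)$ are convex weights supported on the functions that attain the maximum at $x$.
Put $d=s-\bar y_l$ and $\ell(\cdot)=\ip{s,\cdot}-h^*(s)$.
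Then $\ell\le c_l$, $\ell(x)=h(x)$, and $\ell(x_i')\le f_i$ for all earlier records.
Since $x\in\partial h^*(s)$, there are convex weights $(\lambda,\lambda_i)$ with
\begin{equation}\label{eq:comb}
x=\lambda(\bar x_l+d)+\sum_i\lambda_ix_i',\qquad
h(x)=\lambda c_l(\bar x_l+d)+\sum_i\lambda_if_i,
\end{equation}
and $\lambda_i>0$ only if $\ell(x_i')=f_i$.
If $\lambda=\mu=0$, we create no record.
Otherwise we record $d_l=d$ and $\ell_l=\ell$, and we must check that $\|d\|\ge a_l/5$.

Suppose that $\|d\|<a_l/5$.
If $\lambda_i>0$, then $f_i=\ell(x_i')\le L_l(x_i')+\ip{d,x_i'-\bar x_l}$.
By \eqref{eq:slack} and \eqref{eq:size}, $\|d_i\|\le n\|d\|\le na_l/5$.
Consequently \eqref{eq:comb} gives $\|x-\bar x_l\|\le n^2a_l/5$.
If $\mu_i>0$, then $\ell_i(x)\ge h(x)\ge L_l(x)$, so
\[
\tfrac14\|d_i\|^2\le L_l(\bar x_l)-\ell_i(\bar x_l)\le\ip{s_i-\bar y_l,x-\bar x_l}\le\tfrac n4\|d_i\|\cdot n^2a_l/5 .
\]
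In both cases $a_i\le5\|d_i\|\le n^3a_l$, and hence $l-i\le3\rho^{-1}\ln n\le w$.
So every earlier record with positive weight is among those used to define $W$.
Since $(x,y-u)\in\operatorname{gr}(-Q)$, it follows that
\[
\Big(\lambda a_l\big(e_{p_l}-\eta e_{q_l}+d/a_l\big),\ \mu a_l\big(e_{q_l}-\eta e_{p_l}+d/a_l\big)\Big)\in\operatorname{gr}(-Q)+W .
\]
As $\eta+1/5\le1/4$, Lemma~\ref{le:sep} forces $\lambda=\mu=0$. This is a contradiction.

\paragraph{The final function.}
After $k$ queries, let $(\hat x,\hat s)\in\Zc$ be the output, and put $a=a_{k+1}$.
Take two available indices for round $k+1$.
Their two orderings give points $\bar x_{k+1}$ at distance at least $a$ from each other.
Choose the ordering for which $\bar x=\bar x_{k+1}$ satisfies $\|\hat x-\bar x\|\ge a/2$. Define
\[
g(x)=\max\Big\{\max_i\ell_i(x),\ L_{k+1}(x)+\frac a{5n}\|x-\bar x\|\Big\}.
\]
By \eqref{eq:slack} and \eqref{eq:size}, the last function in the maximum is at most $f_i$ at every $x_i'$.
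By construction, so is every $\ell_m$ with $m>i$.

Consider the answer $(x,y)$ of round $l$, and let $g_l=\max_{i\le l}\ell_i$.
We have $y\in\partial g_l(x)$ and $g_l(x)\ge h(x)$, whether or not a record was created.
By \eqref{eq:comb} and convexity, every later function in the definition of $g$ is at most $h(x)$ at $x$.
Thus $g(x)=g_l(x)$, and $y\in\partial g(x)$.
All answers are therefore correct for $g$.
The same argument applied to record $0$ gives $e_1\in\partial g(e_1)$.

Finally, $g(\bar x)=L_{k+1}(\bar x)$ by \eqref{eq:slack}.
With $z^\star=(\bar x,\Phi(\bar x))$, relation \eqref{eq:Phi} gives
\[
G(x,s)\ge G(z^\star)+\frac a{5n}\|x-\bar x\|\qquad((x,s)\in\Zc).
\]
So $z^\star$ solves \eqref{eq:inc}.
Let $z'$ be the midpoint of $z^\star$ and the output $\hat z$, and take $y'\in\partial G(z')$. Then
\[
\gap(\hat z)\ge\ip{y',\hat z-z'}=\ip{y',z'-z^\star}\ge G(z')-G(z^\star)\ge\frac{a^2}{20n}.\qquad\qed
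\]

\subsection{The proof of Theorem~\ref{th:rand}: The randomized lower bound}\label{ap:rand}
Put $N=2k+2\le n/2$, $a_l=\gamma^l/4$ and $\beta=1-a_N^2/(100n)$.
Let $\Zc$ be the product of $n$ cones $\{(x_j,\xi_j)\in\R\times\R^D:\|\xi_j\|\le x_j\}$, with $F=-\sum_j\ln(x_j^2-\|\xi_j\|^2)$.
The dimension $D$ will be large in terms of $n$.
We call $x_j$ the axis and $\xi_j$ the radial part of block $j$.
Let $P$ be the projection onto the $n$ axes.

\paragraph{The random operator.}
Draw distinct $j_1,\dots,j_N\in[n]$ uniformly at random.
Independently for each $l$, draw a uniform unit vector $\theta_l$ in the radial part of block $j_l$.
Let $\mathcal F_l$ be generated by the first $l$ pairs $(j_i,\theta_i)$. Define
\[
U_l=[n]\setminus\{j_1,\dots,j_{l-1}\},\qquad
B_l=\sum_{i<l}a_ie_{j_i}+\{h\in\R^n:\operatorname{supp}h\subset U_l,\ \|h\|\le a_l\},
\]
and let $\mathbf a^l=(a_1,\dots,a_l)$.

Starting from the trivial map $T_0$, choose nonexpansive maps $T_l:\R^n\to\prod_{i\le l}[0,a_i]$ such that $T_l=\mathbf a^l$ on $B_l$ and
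\begin{equation}\label{eq:keep}
T_l(x)=(T_{l-1}(x),0)\quad\text{whenever}\quad\|(T_{l-1}(x),0)-\mathbf a^l\|\le\dist(x,B_l).
\end{equation}
The prescribed values form a nonexpansive map on a subset of $\R^n$.
By Kirszbraun's theorem \cite{Kir}, such a map between Euclidean spaces has a nonexpansive extension to the whole space.
We then project onto the box.
We fix these choices so that $T_l$ depends only on $j_1,\dots,j_{l-1}$.

Let $\Ac_l$ have the graph
\[
\Big\{\Big(\frac{v+w}2,\frac{v-w}2\Big):w=\beta\sum_{i\le l}T_l(Pv)_i\,\theta_i\Big\}.
\]
The map $v\mapsto w$ is a strict contraction.
So $\Ac_l$ is maximally monotone, strongly monotone and everywhere defined \cite{BC}, and \eqref{eq:inc} has a solution.
Our instance is $\Ac=\Ac_N$.

For $x=\one/\sqrt n$ and every $l\le N$,
\[
\dist(x,B_l)^2-\|\mathbf a^l\|^2\ge-\frac2{\sqrt n}\sum_ia_i+\Big(\frac1{\sqrt2}-\frac14\Big)^2-\frac1{16}>0 .
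\]
By \eqref{eq:keep}, $T_N(x)=0$.
So we may take $z^0=y^0$ with axes $1/(2\sqrt n)$ and zero radial parts.
This pair is exactly centered for $t_0=1/(8n)$.

\paragraph{A criterion for a large gap.}
Take $v$ with $Pv=\sum_{l<N}a_le_{j_l}+\frac12a_Ne_{j_N}\in B_N$ and with radial part $(\frac12-\beta)a_N\theta_N$.
The corresponding pair $y'\in\Ac(z')$ has the blocks
\[
z'_{j_l}=\tfrac{a_l}2(1,\beta\theta_l),\quad y'_{j_l}=\tfrac{a_l}2(1,-\beta\theta_l)\quad(l<N),\qquad
z'_{j_N}=\tfrac{a_N}4(1,\theta_N),\quad y'_{j_N}=\tfrac{a_N}4\big(1,(1-4\beta)\theta_N\big),
\]
and all other blocks are zero.
Thus $z'\in\Zc$ and $\ip{y',z'}\le-a_N^2/10$.
If the radial parts of $\hat z\in\Zc$ satisfy
\begin{equation}\label{eq:orth}
|\ip{\theta_N,\hat\xi_{j_N}}|\le\|\hat\xi_{j_N}\|/3,
\end{equation}
then $\ip{y',\hat z}\ge0$.
In that case $\gap(\hat z)\ge a_N^2/10=\gamma^{4k+4}/160$.
It remains to prove that the output satisfies \eqref{eq:orth} with probability at least $9/10$.

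\paragraph{A criterion for an answer to persist.}
Fix $x\in\R^n$ and $m\ge1$, and put $s=\|x_{U_m}\|$.
We claim that $T_N(x)=(T_m(x),0,\dots,0)$ if
\begin{equation}\label{eq:persist}
\sum_{i=m}^{l-1}a_i\big(\rho(s+a_N)-2x_{j_i}\big)\ge0\qquad\text{for all }m<l\le N .
\end{equation}
Since $\|T_m(x)-\mathbf a^m\|\le\dist(x,B_m)$, by \eqref{eq:keep} it suffices to show that
\[
E_l:=\dist(x,B_l)^2-\dist(x,B_m)^2-\sum_{m<i\le l}a_i^2\ge0\qquad(m<l\le N).
\]
Let $H(r,a)=r^2-(r-a)_+^2$, which is nondecreasing in $r\ge0$. Then
\[
\dist(x,B_l)^2=\|x\|^2+\sum_{i<l}(a_i^2-2a_ix_{j_i})-H(\|x_{U_l}\|,a_l).
\]
With $\chi(a)=a^2+H(s,a)$, this gives $E_l\ge\chi(a_m)-\chi(a_l)-2\sum_{i=m}^{l-1}a_ix_{j_i}$.
Now $\chi'(a)=2\max\{a,s\}\ge s+a_N$ for $a\ge a_N$, and $a_m-a_l=\rho\sum_{i=m}^{l-1}a_i$.
This proves the claim.

\paragraph{Simulation with deletions.}
Condition on the random bits of the algorithm.
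Let it make exactly $k$ queries, and let it make dummy queries after producing its output.
We keep a list of queries and tentative answers that forms an initial run of the algorithm.
At time $m=1,\dots,N$, we take the next query after the current list, answer it using $\Ac_m$, and append the result as entry $m$.
We then perform the deletions described below.
The query at time $m$ is $\mathcal F_{m-1}$-measurable.

In the variables $(v,w)$, the equation $Qz+y=u$ reads $v=b+Kw$, where $K=(I+Q)^{-1}(I-Q)$ has norm less than $1$.
So $x=Pv$ solves
\[
x=Pb+\beta\sum_{i\le m}T_m(x)_i\,PK\theta_i .
\]
Let $\tilde x$ solve the same equation with the term $i=m$ omitted.
It is $\mathcal F_{m-1}$-measurable.
Both right-hand sides are $\beta$-contractions, so $\|x-\tilde x\|\le\|PK\theta_m\|/(1-\beta)$.
Also $\E\|PK\theta_m\|^2\le n/D$.
For large $D$, the event $\mathcal E$ that $\|x-\tilde x\|\le\rho a_N/3$ at all $N$ times therefore has probability at least $0.99$.

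For entry $m$, put $\tilde s=\|\tilde x_{U_m}\|$ and $X_i=2|\tilde x_{j_i}|/(\rho\tilde s)$ for $m\le i\le N$, with $X_i=0$ if $\tilde s=0$.
The entry \emph{expires} at time $m+d-1$ if $d$ is the least integer with $X_m+\dots+X_{m+d-1}>d$.
If it is still on the list at that time, we delete it together with all later entries.
This deletes at most $d$ entries.
On $\mathcal E$, an entry that never expires satisfies \eqref{eq:persist}, by summation by parts, because the $a_i$ decrease.
Thus, on $\mathcal E$, the final list is an initial part of the true run on $\Ac_N$.

We now bound the number of deletions.
Given the past, $j_i$ is uniform on a subset of $U_m$ with at least $n/2$ elements. Hence
\[
\Pr(X_i>r\mid\mathcal F_{i-1})\le\min\Big\{1,\ \frac2n\,\#\{j\in U_m:2|\tilde x_j|>\rho\tilde sr\}\Big\}\qquad(r\ge0).
\]
Given $\mathcal F_{m-1}$, we can therefore couple the $X_i$ below independent, identically distributed variables $X_i'\ge0$ with this tail.
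They satisfy $\E X_i'^2\le8/(\rho^2n)=8/M^2$.
Let $S_d$ be the random walk with steps $X_i'-\frac12$ and $S_0=0$.
Expiry with parameter $d$ implies $d<2S_d$.

Kingman's inequality \cite{Kin} states that a random walk with independent, identically distributed steps of mean $-\mu<0$ and variance $\varsigma^2$ satisfies $\E\sup_{d\ge0}S_d\le\varsigma^2/(2\mu)$.
Here $\mu\ge1/4$, so each entry causes at most $32/M^2$ deletions in expectation.
By Markov's inequality, the final list has at least $N/2=k+1$ entries with probability at least $0.99$.

Suppose that this event and $\mathcal E$ both occur.
The first $k$ entries of the final list are correct, and they were present before its $(k+1)$st entry was added at some time $m\le N$.
So the true output is one of at most $N$ points computed during the simulation, each of which is $\mathcal F_{N-1}$-measurable.
Each such point violates \eqref{eq:orth} with probability at most $9/D$.
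For $D\ge900N$, the total failure probability is at most $0.03$. \qed

\end{document}
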